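# Counting the slow modes of a mean-field glass: the zero-temperature entropy of the Fokker–Planck Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Fokker–Planck operator of a mean-field glass, read as a quantum Hamiltonian, is expected to share with the Sachdev–Ye–Kitaev (SYK) model an extensive zero-temperature entropy, equal to the logarithm of the number of metastable states. We prove this for the spherical $p$-spin model, for every $p\ge3$, every bath temperature and typical couplings. The entropy is constant up to a temperature $T_{\rm th}$ strictly above the mode-coupling transition, and then decreases continuously to zero. It takes the same value in all supersymmetric sectors with $o(N)$ fermions. Below $T_{\rm th}$ we also determine the imaginary-time correlation function, which is critical throughout.

## 1. Introduction

A glass relaxes slowly because its evolution operator has many small eigenvalues. How many are there, and does each of them belong to a state that we know how to describe?

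This question underlies the correspondence between glasses and toy black holes proposed by Facoetti, Biroli, Kurchan and Reichman [2] and developed by Kurchan [1]. There the Fokker–Planck operator plays the role of a quantum Hamiltonian, and the metastable states supply its zero-temperature entropy. The link between eigenvalues and states goes back to Gaveau and Schulman [3], whose construction assumes that the slow modes are separated from the others by a gap. Biroli and Kurchan [4] computed the disorder average of the trace at a time-translation invariant saddle point. They recovered the number of Thouless–Anderson–Palmer (TAP) states [5] and the dynamics inside them [6]. These works do not exclude other solutions, or slow modes of another origin.

On the rigorous side, the minima of the energy have been counted [7,8], the spectral gap is known to be exponentially small at low temperature [9,10], and the dynamics has been solved for particular initial conditions [12]. The closest result is due to Ben Arous and Jagannath [11]. For $p\ge4$ they construct exponentially many metastable regions around deep minima, up to the temperature $T_{\rm BBM}$ of Ref. [6]. To our knowledge, neither a sharp lower bound nor a sharp upper bound on the number of slow modes has been proved.

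Here we prove both, without replicas or an ansatz. The main step is to show that *every* almost stationary distribution, however it depends on the couplings, obeys the mode-coupling and TAP equations. Such distributions were introduced as an algorithmic tool in Ref. [13]. We measure their entropy by stochastic localization [14], which was applied to sampling this model in Ref. [15].

## 2. The glass as a quantum system

### 2.1 The model

For vectors of $\mathbb R^N$ write $(a,b)=a\cdot b/N$ and $\|a\|^2=(a,a)$, and let $|a|$ be the Euclidean norm. The spins live on the sphere $\|x\|=1$, with uniform probability $\sigma$. The operators $\nabla,\Delta$ are those of the sphere, and $\partial$ is the Euclidean gradient.

Fix $p\ge3$ and the bath temperature $T$, called $T_s$ in Ref. [1]. The energy divided by $T$ is
$$U(x)=\sqrt{\xi(1)}\,N^{-\frac{p-1}2}\sum_{i_1,\dots,i_p}J_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},\qquad \xi(q)=\frac{q^p}{2T^2},$$
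where $J$ has the standard Gaussian law $\gamma$. Its covariance is $N\xi((x,x'))$. The Langevin generator $\Delta-\nabla U\cdot\nabla$ is conjugate to $-\mathsf H$, where
$$\mathsf H=-\Delta+\tfrac14|\nabla U|^2-\tfrac12\Delta U,\qquad \langle\psi,\mathsf H\psi\rangle=\int|\nabla\psi+\tfrac12\psi\nabla U|^2d\sigma .$$
The Hamiltonian of Ref. [1] is $T^2\mathsf H/2$. Thus $Z(t)=\operatorname{tr}e^{-t\mathsf H}$ is its partition function at inverse quantum temperature $\beta_q=2t/T^2$. Let $\mathcal N(E)$ count the eigenvalues of $\mathsf H$ in $[0,E]$.

Three functions on $[0,1)$ will recur:
$$\phi(q)=\frac1{1-q}+\xi'(1)-\xi'(q),\qquad z(q)=(1-q)^2\xi''(q),$$
$$\zeta(q)=\xi(1)-\xi(q)-(1-q)\xi'(q).$$
Note that $\phi'=(1-z)/(1-q)^2$. We denote by $Q(\mu)$ the largest root of $\phi(q)=\mu$, when there is one. The function $z$ is unimodal, with maximum $T_{\rm th}^2/T^2$ at $q=(p-2)/p$, where
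$$T_{\rm th}^2=\frac{2(p-1)}p\Big(\frac{p-2}p\Big)^{p-2}.$$
For $T<T_{\rm th}$, let $q_{\rm th}$ be the larger root of $z=1$ and put $\mu_{\rm th}=\phi(q_{\rm th})$.

Below, $K$ denotes constants independent of $N$ and $t$. We use an event $\Omega_N$, of probability tending to one, on which two properties hold:

- The symmetric multilinear form of $U$ is bounded by $KN\prod_i\|v_i\|$. Hence $\partial U$ and $\partial^2U$ are bounded and Lipschitz on the ball $\|m\|\le1$.
- Uniformly on this ball, the eigenvalue distribution of $\partial^2U(m)$ converges to the semicircle of variance $\xi''(\|m\|^2)$.

Both follow from a union bound over a net. For the second, the Hessian on $m^\perp$ is a GOE matrix, whose spectrum concentrates at speed $N^2$.

### 2.2 Results

The TAP complexity [5] may be written as
$$\Sigma(z)=\frac12\Big[\ln\frac{p-1}z-\frac{p-2}p+\frac zp-\frac{p-1}{pz}\Big].$$
It is strictly increasing on $(0,1]$, and $\Sigma(1)=\frac12\ln(p-1)-\frac{p-2}p>0$. Define
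$$s_0(T)=\max\Big\{0,\ \Sigma\big(\min\{1,\,T_{\rm th}^2/T^2\}\big)\Big\}.\tag{1}$$

**Theorem 1.** *Let $p\ge3$ and $T>0$.*

*(a) If $E_N=o(N)$ and $\ln E_N=o(N)$, then $N^{-1}\ln\mathcal N(E_N)\to s_0$ in probability.*

*(b) The zero-temperature entropy is $s_0$:*
$$\lim_{t\to\infty}\limsup_{N\to\infty}\mathbb E\,\big|N^{-1}\ln Z(t)-s_0\big|=0 .$$
*The same limit holds along any $t_N\to\infty$ with $\ln t_N=o(N)$.*

*(c) For each $\epsilon>0$ there is $c>0$ such that $\mathcal N(e^{-cN})\ge e^{N(s_0-\epsilon)}$ with probability tending to one.*

The entropy vanishes at $T_{\rm BBM}=T_{\rm th}/\sqrt{z_0}$, where $z_0<1$ solves $\Sigma(z_0)=0$. It has no singularity at the mode-coupling temperature $T_{\rm mct}<T_{\rm th}$. For $p=3$ one has $T_{\rm mct}=\sqrt{3/8}$, $T_{\rm th}=2/3$ and $T_{\rm BBM}\approx0.79$.

Correlations are governed by the mode-coupling equation with $C(0)=1$:
$$C'(\tau)=-1+\big(\mu-\xi'(1)\big)\big(1-C(\tau)\big)-\int_0^\tau\xi'\big(C(\tau-u)\big)\,C'(u)\,du.\tag{2}$$
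By Gronwall's lemma it has at most one $C^1$ solution.

**Theorem 2.** *Let $T<T_{\rm th}$, and let $t=t_N\to\infty$ with $\ln t_N=o(N)$. For each $\tau\ge0$, in probability,*
$$\frac1{NZ(t)}\sum_i\operatorname{tr}\big[e^{-(t-\tau)\mathsf H}x_i\,e^{-\tau\mathsf H}x_i\big]\longrightarrow C(\tau),$$
*where $C$ solves (2) with $\mu=\mu_{\rm th}$. This function decreases to $q_{\rm th}$, and $\int_0^\infty(C-q_{\rm th})\,d\tau=\infty$.*

Finally, let $\mathsf H_n$ be the supersymmetric extension of $\mathsf H$ in the sector with $n$ fermions, that is, the Witten Laplacian on $n$-forms.

**Theorem 3.** *If $n=o(N)$, then $N^{-1}\ln\operatorname{tr}e^{-t\mathsf H_n}\to s_0$ in probability, as $N\to\infty$ and then $t\to\infty$.*

### 2.3 From the trace to an information

We write $\mathrm{KL}$ for relative entropy, $I$ for mutual information, and $\mathcal D(\pi)=\mathrm{KL}(\pi\|\sigma)$.

Consider random pairs $(\omega,x)$, indexed by a sequence of values of $N$. The label $\omega$ includes $J$. Given $\omega$, the configuration $x$ has a smooth positive density $\pi_\omega$. We call the family *quasi-stationary* if

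- (Q1) $J\in\Omega_N$ almost surely, and $\mathrm{KL}(\mathrm{law}(J)\|\gamma)=o(N)$;
- (Q2) $\mathbb E|\nabla\ln\pi_\omega(x)+\nabla U(x)|^2=o(N)$.

We say that it *has multiplier $\mu$* if, in addition, $1-pU(x)/N\to\mu$ in probability.

Condition (Q2) gives $\mathbb E|\nabla\ln\pi_\omega|^2\le KN$. The log-Sobolev inequality of the sphere then gives $\mathbb E\mathcal D(\pi_\omega)\le KN$. If $\nu_J$ is the law of $x$ given $J$ alone, then
$$I(\omega;x\,|J)=\mathbb E\mathcal D(\pi_\omega)-\mathbb E\mathcal D(\nu_J).\tag{3}$$

Sections 3 and 4 prove the following.

**Proposition 4.** *Every quasi-stationary family satisfies $\limsup N^{-1}I(\omega;x|J)\le s_0$. If $T<T_{\rm th}$ and $N^{-1}I(\omega;x|J)\to s_0$, then the family has multiplier $\mu_{\rm th}$.*

To see why this bounds the trace, fix $J\in\Omega_N$ and let $\mathcal K_t$ be the kernel of $e^{-t\mathsf H}$. Draw $(x',x)$ with the symmetric density $\mathcal K_{t/2}(x',x)^2/Z(t)$. Then $\pi_{x'}=\mathcal K_{t/2}(x',\cdot)^2/\mathcal K_t(x',x')$.

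The Langevin transition density over a time $t/2$ is $P_{x'}(x)=\mathcal K_{t/2}(x',x)e^{(U(x')-U(x))/2}$. Since $x$ and $x'$ have the same law,
$$I(x';x)-\ln Z(t)=\mathbb E\ln\frac{\mathcal K_{t/2}(x',x)^2}{\mathcal K_t(x,x)\mathcal K_t(x',x')}=2\,\mathbb E\,\mathrm{KL}(\pi_{x'}\|P_{x'})\ \ge0.\tag{4}$$

Next, $\mathsf H\ge-\Delta-KN$. Counting spherical harmonics gives $\operatorname{tr}e^{\Delta}\le(1-e^{-1/2})^{-N}$, so $\ln Z(1)\le KN$. As $\ln Z$ is convex and nonnegative,
$$\mathbb E|\nabla\ln\pi_{x'}+\nabla U|^2=-4\,\frac{d\ln Z}{dt}\le\frac{KN}{t-1}.$$

Now let $t_N\to\infty$. Suppose that $\ln Z(t_N)>N(s_0+\epsilon)$ with probability bounded below along a subsequence. Condition $J$ on this event and on $\Omega_N$, and take $\omega=(J,x')$. The family is quasi-stationary, and (4) contradicts Proposition 4. Hence
$$N^{-1}\ln Z(t_N)\le s_0+o(1)\quad\text{in probability, for every }t_N\to\infty.\tag{5}$$

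Parts (a) and (b) of Theorem 1 follow from (5), part (c), and the inequalities $e^{-tE}\mathcal N(E)\le Z(t)$. The iterated limit in (b) follows by a diagonal argument. Uniform integrability holds because $N^{-1}\ln Z(1)$ is bounded by an affine function of the multilinear norm of $U/N$. Part (c) is proved in Section 5.

## 3. Dynamics in a quasi-stationary distribution

Take a quasi-stationary family with multiplier $\mu$. Fix $\kappa\ge0$ and reveal the field
$$y=\kappa x+\sqrt\kappa\,g,$$
where $g$ is an independent standard Gaussian vector. Given $(\omega,y)$, the law of $x$ is proportional to $\pi_\omega e^{y\cdot x}$. Let $x_s$ be the reversible diffusion with this stationary law, started at $x_0=x$. Its generator is $L+\varepsilon\cdot\nabla$, where
$$L=\Delta+\nabla(y\cdot x-U)\cdot\nabla,\qquad\varepsilon=\nabla\ln\pi_\omega+\nabla U .$$
Put $\mu_\kappa=\mu+\kappa$.

**Proposition 5.** *The root $q=Q(\mu_\kappa)$ exists.*

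*(i) In probability, $(x_s,x_{s+\tau})\to C(\tau)$. Here $C$ solves (2) with $\mu_\kappa$ in place of $\mu$, and decreases to $q$.*

*(ii) Let $m=t^{-1}\int_0^tx_s\,ds$ and $\lambda=(1+z(q))/(1-q)$. In probability, as $N\to\infty$ and then $t\to\infty$,*
$$\|m\|^2\to q,\qquad(m,x)\to q,\qquad(m,y)\to\kappa,\qquad\|\partial U(m)+\lambda m-y\|\to0.\tag{6}$$

The proof fills this section. The symbol $o(1)$ refers to $N\to\infty$ at fixed times, in probability.

### 3.1 Time-translation invariance and monotonicity

Euler's identity gives
$$Lx=y-\partial U-\big[1-\tfrac1N+(y,x)-pU/N\big]x .$$
By stationarity, $Lx_s=b(x_s)+o(1)$ in mean square, where $b(x)=y-\partial U(x)-\mu_\kappa x$. Using (Q2), we obtain
$$x_s=x_0+\int_0^sb(x_u)\,du+\sqrt2B_s+o(1).\tag{7}$$
Here $B$ is a Brownian motion in $\mathbb R^N$, independent of $(\omega,y,x_0)$. The radial component of the noise has been absorbed in the error.

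Extend $b$ outside the ball as a Lipschitz function, and let $X_s(x_0,B)$ solve (7) without the error. By Gronwall's lemma, $\|x_s-X_s\|=o(1)$, and $X_s$ is Lipschitz in both arguments. Put $c_\tau(x)=\mathbb E_B(x,X_\tau(x,B))$. Gaussian concentration gives $(x_s,x_{s+\tau})=c_\tau(x_s)+o(1)$.

If $f$ is Lipschitz for $\|\cdot\|$, reversibility gives
$$\mathbb E\big(f(x_s)-f(x_0)\big)^2\le2s\,\mathbb E|\nabla f|^2=O(1/N).$$
Therefore $(x_s,x_{s+\tau})=c_\tau(x_0)+o(1)$ for every $s$.

For bounded Lipschitz $f$, consider
$$\mathbb E\big[f(x_0)f(x_\tau)(x_0,x_\tau)\big]=\mathbb E[f^2c_\tau]+o(1).$$
By the spectral theorem, the left side is nonnegative and nonincreasing in $\tau$. Choose $f=\min\{1,(-c_\tau)_+\}$, and then $f=\min\{1,(c_{\tau'}-c_\tau)_+\}$ with $\tau'>\tau$. This shows that, up to $o(1)$, $c_\tau(x_0)$ is itself nonnegative and nonincreasing.

By (7), the overlaps $(x_s,x_u)$ and $(x_s,b(x_u))$ are asymptotically equicontinuous. Along a subsequence they converge in law, locally uniformly:
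$$(x_s,x_u)\to C(s-u),\qquad(x_s,b(x_u))\to G(s-u),\qquad G(r)=C'(|r|).\tag{8}$$
The function $C$ is even, and is random at this stage. On $[0,\infty)$ it decreases from $1$ to some $q\ge0$.

For $u>s$, the formula for $G$ follows by multiplying the increments of (7) by $x_s$. For $u<s$ it follows by time reversal. Also $G(0)=-1$, by the definition of $b$.

### 3.2 A Gaussian identity

For a tensor $F$, let $U_F$ be the energy with $F$ in place of $J$. Define
$$[v_1,\dots,v_p]=\sqrt{\xi(1)}\,N^{-\frac{p-1}2}\,\mathrm{Sym}(v_1\otimes\dots\otimes v_p).$$
For this tensor, $U_F(x)=N\xi(1)\prod_i(v_i,x)$. If the $\|v_i\|$ are bounded, then
$$LU_F(x)=N\xi(1)\sum_i(v_i,Lx)\prod_{j\ne i}(v_j,x)+O(1).\tag{9}$$

Fix $\tau$. For $a\in[0,\tau]^p$ set
$$F^a=\int_0^{t-\tau}\Big([x_{s+a_1},\dots,x_{s+a_p}]-[x_s,\dots,x_s]\Big)ds .$$
Define $F^a_v$ in the same way, with the last entry of both brackets replaced by a vector $v$.

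**Lemma 6.** *Let $F$ be $F^a$, or a fixed average over $a$ of $F_v^a$. In probability, as $N\to\infty$ and then $t\to\infty$, and uniformly in $\|v\|\le1$,*
$$\frac1{Nt}\Big[J\cdot F-\frac12\int_0^tLU_F(x_u)\,du\Big]\to0 .$$

*Proof.* Define a reference law $\mathbb P_0$ as follows. Take $J\sim\gamma$ and $x_0\sim\sigma$ independently, form $y$ as before, and run the diffusion with generator $L$ up to time $t$. By Girsanov's formula, the true law of $(J,y,\text{path})$ has relative entropy at most
$$\mathrm{KL}(\mathrm{law}(J)\|\gamma)+\mathbb E\mathcal D(\pi_\omega)+\tfrac t4\mathbb E|\varepsilon|^2\le KN$$
for large $N$. The constant does not depend on $t$.

Under $\mathbb P_0$, given $y$ and the path, $J$ is Gaussian with density proportional to $e^{-A(J)}$, where
$$A=\tfrac12|J|^2+\tfrac12\big[U(x_t)-U(x_0)\big]+\int_0^t\Big(\tfrac14|\nabla(U-y\cdot x)|^2-\tfrac12\Delta U\Big)du .$$
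Its derivatives in the direction $F$ are
$$\partial_FA=J\cdot F+\tfrac12\big[U_F(x_t)-U_F(x_0)\big]-\tfrac12\int_0^tLU_F\,du,$$
$$\partial_F^2A=|F|^2+\tfrac12\int_0^t|\nabla U_F|^2du .$$

Our test tensors span a space of dimension at most $N$, determined by the path. Let $Y$ be the supremum of $(\partial_FA)^2/\partial_F^2A$ over this space. Under $\mathbb P_0$ it is conditionally chi-squared, so $\mathbb E_0e^{Y/4}\le2^{N/2}$. The entropy inequality then gives $\mathbb EY\le KN$ under the true law.

Since $C$ is monotone on each half-line, $\int_{\mathbb R}|C(r+a)-C(r)|\,dr\le2|a|$. Together with (8), this gives the following bounds, with probability tending to one:
$$|U_F(x_u)|\le K_\tau N,\qquad\|\partial U_F(x_u)\|\le K_\tau,\qquad|F|^2\le K_\tau tN .$$

The first is immediate. For the second, consider the term of the gradient proportional to $x_{s+a_i}$ and shift $s$ by $a_i$. This costs a boundary term $O(\tau)$. The coefficient of $x_s$ is then a difference of products of $C$ whose arguments differ by at most $\tau$, so it is integrable in $s$. The term proportional to $v$ needs no shift. For the third, bound the norm by that of the unsymmetrized tensor. Its square is a double integral of differences of the same kind.

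Thus $|\partial_FA|\le K_\tau\sqrt{YtN}$, and the boundary terms are $O(K_\tau N)$. Dividing by $Nt$ proves the lemma. ∎

### 3.3 The mode-coupling equation

Apply Lemma 6 with $a=(0,\dots,0,\tau)$ and multiply by $p$. The term $J\cdot F$ is evaluated from
$$(x_{s+\tau},\partial U(x_s))\to\kappa-\mu_\kappa C(\tau)-C'(\tau).$$
The other term is evaluated from (8), (9) and the integrability of $G$. We obtain, almost surely,
$$\mu_\kappa\big(1-C(\tau)\big)-C'(\tau)-1=W(\tau)-W(0),$$
where
$$W(\tau)=\frac12\int_{\mathbb R}\Big[G(u-\tau)\,\xi'(C(u))+\xi''(C(u))\,G(u)\,C(u-\tau)\Big]du .$$
For $u>\tau$ the integrand is the derivative of $C(u-\tau)\xi'(C(u))$, and for $u<0$ it is minus this derivative. An integration by parts on $(0,\tau)$ then gives
$$W(\tau)=q\xi'(q)-\xi'(1)C(\tau)+\int_0^\tau\xi'(C(\tau-u))\,C'(u)\,du .$$
This is Eq. (2). By uniqueness, $C$ is deterministic and the whole sequence converges.

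Letting $\tau\to\infty$ in (2) gives $q<1$ and $\phi(q)=\mu_\kappa$. Monotonicity of $C$ also gives
$$C'\ge(1-C)\big(\mu_\kappa-\phi(C)\big).$$
The right side is a polynomial in $C$ that vanishes at every root of $\phi=\mu_\kappa$. By comparison, $C$ cannot cross such a root, so $q=Q(\mu_\kappa)$. This is the maximum property of mode-coupling theory [16]. Part (i) is proved.

### 3.4 The TAP equation

The first three limits in (6) follow from (i) and stationarity. For the last, average $F_v^a$ uniformly over $a$. This replaces each shifted entry by $m_s=\tau^{-1}\int_0^\tau x_{s+r}\,dr$.

Take the limits $N\to\infty$, $t\to\infty$, $\tau\to\infty$, in this order. By (i), $\|m_s-m\|\to0$. By (7), $t^{-1}\int_0^tb(x_u)\,du\to0$. Hence
$$\frac{p\,J\cdot F}{Nt}=\frac1t\int_0^{t-\tau}\big(v,\partial U(m_s)-\partial U(x_s)\big)ds=\big(v,\ \partial U(m)-y+\mu_\kappa m\big)+\text{vanishing terms}.$$

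Let $\bar C$ and $\bar G$ be the averages of $C$ and $G$ over shifts in $[0,\tau]$. By (8) and (9), up to terms that vanish as $N\to\infty$ and then $t\to\infty$,
$$\frac p{2Nt}\int_0^tLU_F\,du=\frac1{2t}\int_0^t\big[\alpha_\tau\,(v,b(x_u))+\beta_\tau\,(v,x_u)\big]du ,$$
where
$$\alpha_\tau=\int_{\mathbb R}\big[\xi'(\bar C)-\xi'(C)\big],\qquad\beta_\tau=\int_{\mathbb R}\big[\xi''(\bar C)\bar G-\xi''(C)G\big].$$
Both integrals converge absolutely, which justifies extending them to $\mathbb R$.

The $\alpha_\tau$ term vanishes as $t\to\infty$, by (7). As $\tau\to\infty$, $\bar C\to q$ uniformly, while $\bar G\le0$ and $\int\bar G=-2(1-q)$. Therefore
$$\tfrac12\beta_\tau\to\xi'(1)-\xi'(q)-(1-q)\xi''(q).$$
Equate the two expressions by Lemma 6, use $\mu_\kappa=\phi(q)$, and take the supremum over $v$. This gives (6). ∎

## 4. How many states can there be?

We estimate the two terms of (3), first for a family with multiplier $\mu$.

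### 4.1 The entropy inside a state

**Lemma 7.** *One has*
$$\limsup\frac1N\mathbb E\mathcal D(\pi_\omega)\le d(\mu):=\frac12\int_0^\infty\Big[\frac1{1+\kappa}-1+Q(\mu+\kappa)\Big]d\kappa .$$

*Proof.* Write $y_\kappa$ for the field of strength $\kappa$. The information–error identity [17] states that
$$\frac d{d\kappa}I(x;y_\kappa|\omega)=\frac12\,\mathbb E\big|x-\mathbb E[x|\omega,y_\kappa]\big|^2 .$$
By the spectral theorem, $\mathbb E\|\mathbb E[x|\omega,y_\kappa]\|^2\le\mathbb E(x_0,x_\tau)$ for every $\tau$. Proposition 5 and Fatou's lemma give, for each $\Lambda>0$,
$$\liminf\frac1NI(x;y_\Lambda|\omega)\ge\frac12\int_0^\Lambda\big(1-Q(\mu+\kappa)\big)d\kappa .$$

Let $\hat\pi_\omega$ be the law of $y_\Lambda/\|y_\Lambda\|$ given $\omega$. Compare the law of $y_\Lambda$ with the centred Gaussian of variance $\Lambda^2+\Lambda$. Data processing gives
$$\mathbb E\mathcal D(\hat\pi_\omega)\le\tfrac N2\ln(1+\Lambda)-I(x;y_\Lambda|\omega).$$

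On a manifold of nonnegative Ricci curvature, the HWI inequality [18] states that
$$\mathcal D(\pi)\le\mathcal D(\hat\pi)+W_2(\pi,\hat\pi)\Big(\int|\nabla\ln\pi|^2d\pi\Big)^{1/2},$$
where $W_2$ is the Wasserstein distance. Here $\mathbb EW_2^2\le KN/\Lambda$, so the last term is at most $KN/\sqrt\Lambda$ on average. Let $\Lambda\to\infty$. ∎

Clearly $d'(\mu)=\frac12(1-Q(\mu))$ almost everywhere. If $z\le1$ on $[q,1)$, then $\phi$ is increasing there, and the substitution $\mu+\kappa=\phi(r)$ gives
$$d(\phi(q))=\tfrac12\zeta(q)-\tfrac12\ln(1-q).\tag{10}$$

### 4.2 The entropy of all states together

For $\kappa\ge0$, put $q=Q(\mu+\kappa)$, $w=1-q$, $z=z(q)$ and $k=\kappa w/q$. Define
$$\Sigma(z,k)=\frac12\ln\frac{(p-1)(1-k)}z+\frac{1+z}2-\frac{(p-1)wk(1-k)}{2z}-\frac{(p-1)(1+z-k)^2}{2pz}.$$
Then $\Sigma(z,0)=\Sigma(z)$. We shall use two identities that follow from $\xi(q)\propto q^p$:
$$\xi'(q)=\frac{qz}{(p-1)w^2},\qquad\phi(q)=1+\lambda q+p\zeta(q).\tag{11}$$

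**Lemma 8.** *If $q>0$, $z\le1$ and $k<1$, then*
$$\liminf\frac1N\mathbb E\mathcal D(\nu_J)\ge\tfrac12\zeta(q)-\tfrac12\ln w-\Sigma(z,k).$$

*Proof.* Let $\mathcal A_\delta$ be the event that $J\in\Omega_N$ and that the following hold with errors at most $\delta^2$:

- $1-pU(x)/N=\mu$, $\|g\|=1$ and $(x,g)=0$;
- some $m$ satisfies the four relations (6).

By Proposition 5, its probability tends to one. Under $\mathbb P_0$, the variables $J,x,g$ are independent. The relative entropy of their true law is $\mathbb E\mathcal D(\nu_J)+o(N)$. By the entropy inequality, it suffices to bound $\mathbb P_0(\mathcal A_\delta)$.

Given such an $m$, put $M=\partial^2U(m)+\lambda$. Consider the ellipsoid of points $m'=m+h$ with $\|(M^2+\delta^{1/2})^{1/2}h\|\le\delta$. On it $\|h\|\le\delta^{3/4}$, and Taylor's formula gives
$$\|\partial U(m')+\lambda m'-y\|\le\delta':=\delta+K\delta^{3/2}.$$

For $z\le1$, the mean of $\ln(\lambda+s)$ under the semicircle of variance $\xi''(q)$ is $\ell=-\ln w+z/2$. So the ellipsoid has volume at least $\mathrm{vol}(B_\delta)e^{-N(\ell+o_\delta(1))}$, where $B_\delta=\{\|h\|\le\delta\}$.

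We apply Markov's inequality to the volume of admissible points $m'$. Up to factors $e^{No_\delta(1)}$, its expectation is $\mathrm{vol}(B_{\delta'})$ times three factors.

1. *The volume allowed by the overlaps.* The component of $m'$ orthogonal to $x$ and $y$ has squared norm $q-q^2-\kappa w^2=qw(1-k)$. This gives $[2\pi e\,qw(1-k)]^{N/2}$.

2. *The density of $\partial U(m')$ at $y-\lambda m'$.* The variance is $\xi'(q)$ across $m'$ and $p\xi'(q)$ along it. The density is
$$(2\pi\xi'(q))^{-N/2}\exp\Big\{-N\Big[\frac{\kappa(1-k)}{2\xi'(q)}+\frac{(\lambda q-\kappa)^2}{2pq\,\xi'(q)}\Big]\Big\}.$$

3. *The conditional probability of the value of $U(x)$.* Given this gradient, $U(x)$ has mean $N(\kappa-\lambda q)/p$ and variance $N\zeta(q)$. By (11), the required value $N(1-\mu)/p$ lies $N\zeta(q)$ below the mean. This gives $e^{-N\zeta(q)/2}$.

The volumes of the two balls cancel as $\delta\to0$. Multiplying the three factors by $e^{N\ell}$ and using (11), we find
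$$\limsup\frac1N\ln\mathbb P_0(\mathcal A_\delta)\le\tfrac12\ln w-\tfrac12\zeta(q)+\Sigma(z,k)+o_\delta(1).\qquad∎$$

### 4.3 Comparing the two

**Stable case: $z\le1$ on $[Q(\mu),1)$.** Take $\kappa=0$. If $q>0$, then (3), (10) and the two lemmas give
$$\limsup N^{-1}I(\omega;x|J)\le\Sigma(z(q))\le s_0 .$$
If $q=0$, then $U(x)/N\to-\xi(1)$. This event has $\mathbb P_0$-probability $e^{-N\xi(1)/2+o(N)}$, and $d(\mu)=\xi(1)/2$. The information is therefore $o(N)$.

**Remaining case: $T<T_{\rm th}$ and $\mu<\mu_{\rm th}$.** Take $\kappa=\mu_{\rm th}-\mu$, so that $q=q_{\rm th}$, $z=1$ and $w<2/p$. We check below that $k<1$. The lemmas then bound $\limsup N^{-1}I(\omega;x|J)$ by
$$\mathcal B(k)=\Sigma(1,k)-\frac12\int_{\mu_{\rm th}-qk/w}^{\mu_{\rm th}}\big(1-Q(\mu')\big)d\mu' .$$
We show that $\mathcal B$ is strictly decreasing.

For $k>0$, let $r=Q(\mu_{\rm th}-qk/w)<q$. By (11),
$$k=\frac{q-r}q\Big[\frac1{1-r}-\frac\rho w\Big],\qquad\rho=\frac1{q-r}\int_r^q\Big(\frac sq\Big)^{p-2}ds .$$
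Since $q-r\le q(1-r)$, we have $k<1$.

Put $a=(p-2)(q-r)/(q+r)$. Jensen's inequality gives
$$\rho\ge\Big(1+\frac{q-r}{q+r}\Big)^{-(p-2)}\ge e^{-a}\ge\frac{2-a}{2+a}.$$
With $X=p-2-\frac p2(q+r)$, this yields
$$k\le\frac{2(q-r)^2X}{qw(1-r)\,[\,2(q+r)+(p-2)(q-r)\,]}\le\frac{2X}{pw}.\tag{12}$$
The first inequality forces $X>0$. The second then follows because the bracket is at least $p(q-r)$.

Now differentiate $\mathcal B$, and use $1/(1-k)\ge1+k$ and $1-r=\frac2p(X+2)-w$:
$$\begin{aligned}\mathcal B'(k)&=-\frac1{2(1-k)}-\frac{(p-1)w(1-2k)}2+\frac{(p-1)(2-k)}p-\frac{q(1-r)}{2w}\\&\le-\frac{(2-pw)^2}{2pw}-\frac{qX}{pw}+k\Big[(p-1)w-\frac{p-1}p-\frac12\Big].\end{aligned}$$
Since $w<2/p$, the bracket is at most $(p-2)/(2p)\le q/2$. By (12), the last two terms have a nonpositive sum. Hence $\mathcal B(k)<\mathcal B(0)=\Sigma(1)=s_0$.

In both cases the bound is at most $s_0$. For $T<T_{\rm th}$ it is strictly smaller unless $\mu=\mu_{\rm th}$.

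### 4.4 Removing the constraint on the energy

For a general quasi-stationary family, add to the label the measurement
$$\hat\mu=1-pU(x)/N+N^{-1/2}g',$$
with $g'$ a scalar standard Gaussian. It carries information $O(\ln N)$. It changes $\nabla\ln\pi_\omega$ by $-pN^{-1/2}g'\nabla U$, whose mean square is $O(1)$.

Conditionally on $\hat\mu$, let $R(\hat\mu)$ be the sum of the quantities in (Q1) and (Q2), divided by $N$, and of the mean square of $1-pU(x)/N-\hat\mu$. Let $i(\hat\mu)$ be the conditional value of $N^{-1}I(\omega;x|J)$. Then
$$\mathbb ER\to0,\qquad i\le K(1+R),\qquad N^{-1}I(\omega;x|J)\le\mathbb E\,i(\hat\mu)+o(1).$$

Choose $\eta_N\to0$ with $\mathbb P(R>\eta_N)\to0$. The event $R>\eta_N$ contributes $o(1)$ to $\mathbb Ei$.

Any sequence of values $\hat\mu_N$ with $R(\hat\mu_N)\le\eta_N$ has a convergent subsequence. Along it, the conditioned family is quasi-stationary and has the limit as multiplier. By Section 4.3, $i\le s_0+o(1)$ uniformly on $\{R\le\eta_N\}$.

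For $T<T_{\rm th}$, the same argument bounds $i$ away from $s_0$ on the part of this set where $|\hat\mu-\mu_{\rm th}|\ge\epsilon$. Both assertions of Proposition 4 follow. ∎

## 5. Constructing the states

We prove Theorem 1(c), which is trivial if $s_0=0$. Otherwise fix $z$ with $z_0<z<\min\{1,T_{\rm th}^2/T^2\}$. Let $q>(p-2)/p$ solve $z(q)=z$, and put
$$e_*=-\sqrt{\xi(1)(p-1)/p}\;\big(z^{1/2}+z^{-1/2}\big).$$

We use two published results.

- The number of critical points with $U/N\le e_*$ is $e^{N\Sigma(z)+o(N)}$, both in expectation [7] and in probability [8].
- Consider a spherical model with covariance $N\tilde\xi$, where $\tilde\xi(0)=\tilde\xi'(0)=0$. If $\tilde\xi(s)+\ln(1-s)+s\le0$ on $[0,1)$, then $N^{-1}\ln\int e^{-\tilde U}d\sigma\to\tilde\xi(1)/2$ [20].

### 5.1 The neighbourhood of a minimum

Following Refs. [19,11], condition on a point $\theta$ being critical, with $U(\theta)=Ne_*$. On the slice $(x,\theta)=\sqrt r$, the energy has mean $Ne_*r^{p/2}$. Its fluctuations form a spherical model with
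$$\tilde\xi_r(s)=\xi\big(r+(1-r)s\big)-\xi(r)-(1-r)\xi'(r)s,\qquad\tilde\xi_r(1)=\zeta(r).$$
The expected Boltzmann weight of the slice therefore has exponent
$$f(r)=-e_*r^{p/2}+\tfrac12\ln(1-r)+\tfrac12\zeta(r).$$
Its derivative is
$$f'(r)=\tfrac12\sqrt{\xi''(r)}\,\Big[z^{1/2}+z^{-1/2}-z(r)^{1/2}-z(r)^{-1/2}\Big].$$
Since $z<1$ and $z'(q)<0$, we have $f'(q)=0$ and $f''(q)<0$.

Moreover, $(1-s)^2\tilde\xi_q''(s)=z(q+(1-q)s)<1$. So the criterion above applies at $r=q$, and the actual weight of that slice has exponent $f(q)$.

Put $u_*=e_*q^{p/2}-\zeta(q)$. Since $-pe_*q^{p/2}=\lambda q$, Eq. (11) gives $1-pu_*=\phi(q)$.

On the slice $r$, the expected weight of the points with $U/N\approx u$ has exponent
$$f(r)-\frac{\big(u-e_*r^{p/2}+\zeta(r)\big)^2}{2\zeta(r)}.$$
For small fixed $\delta$ and $c_1$, and for $|r-q|\le2\delta$, this is at most $f(q)-2c_1[(r-q)^2+(u-u_*)^2]$.

Call a critical point $\theta$ with $U(\theta)/N\in[e_*-\epsilon,e_*]$ *good* if it has three properties:

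1. Its Hessian on the sphere is at least a fixed $c_0>0$.
2. The slice $r=q$ has weight at least $e^{N(f(q)-K\epsilon)}$.
3. With $r=(x,\theta)^2$, the integral over the band $(x,\theta)>0$, $|r-q|\le2\delta$ satisfies
$$\int e^{-U+c_1N[(r-q)^2+(U/N-u_*)^2]}\,d\sigma\le e^{N(f(q)+K\epsilon)}.$$

Each property fails with exponentially small conditional probability. For the first, the Hessian is a GOE matrix with edge $2\sqrt{\xi''(1)}$, shifted by at least $-pe_*>2\sqrt{\xi''(1)}$. The second follows from Gaussian concentration, and the third from Markov's inequality.

Now apply the Kac–Rice formula and the Cauchy–Schwarz inequality. The root mean square of the GOE determinant has the same exponential order as its mean modulus. So the expected number of points in the window that are not good is at most $e^{N(\Sigma(z)-c(\epsilon))}$, with $c(\epsilon)>0$. Points below the window are also exponentially fewer, since $\Sigma$ is strictly increasing.

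Letting $\epsilon\to0$ slowly with $N$, we obtain $\mathcal M=e^{N\Sigma(z)+o(N)}$ good points, with probability tending to one. On $\Omega_N$, the first property keeps them a fixed distance apart in $\|\cdot\|$.

### 5.2 The states are distinct

For each good point take the normalized function
$$\psi_\theta\propto\chi\big((x,\theta)\big)\,e^{-U/2}.$$
The smooth cutoff $\chi$ takes values in $[e^{-N^2},1]$. It equals $1$ on the inner band $|r-q|\le\delta$ and $e^{-N^2}$ outside the band.

On $\Omega_N$, the weight of the slice also bounds that of the inner band from below, up to $e^{o(N)}$. Properties 2 and 3 then give, for some fixed $c>0$,
$$\langle\psi_\theta,\mathsf H\psi_\theta\rangle=\frac{\int|\nabla\chi|^2e^{-U}d\sigma}{\int\chi^2e^{-U}d\sigma}\le e^{-2cN}.\tag{13}$$
They also show that $(x,\theta)\to\sqrt q$ and $U(x)/N\to u_*$ under $\psi_\theta^2$.

Different bands may intersect, so we must still show that these functions are essentially independent. Condition $J$ on the events above, choose a good $\theta$ uniformly, and draw $x$ from $\psi_\theta^2$. This family is quasi-stationary with multiplier $\phi(q)$, and $Q(\phi(q))=q$.

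Apply Proposition 5 with $\kappa=0$. It gives $\|m\|^2\to q$, while stationarity gives $(m,\theta)\to\sqrt q$. Hence $\|m-\sqrt q\,\theta\|\to0$.

By Section 3.1, $m$ is approximated by $t^{-1}\int_0^tX_s(x,B)\,ds$, which depends only on $J$, $x$ and the independent noise $B$. For large fixed $t$, the good point nearest to this average, divided by $\sqrt q$, is therefore $\theta$ with probability tending to one.

Let $h_\theta(x)$ be the probability over $B$ that this rule returns $\theta$. Then $\sum_\theta h_\theta=1$, and the average of $\langle\psi_\theta,h_\theta\psi_\theta\rangle$ over good points tends to one in probability.

Let $\Pi$ project onto the eigenvalues in $[0,e^{-cN}]$. By (13), $\Pi\psi_\theta$ differs from $\psi_\theta$ by at most $e^{-cN/2}$ in $L^2$. Hence
$$\mathcal N(e^{-cN})=\sum_\theta\operatorname{tr}(\Pi h_\theta\Pi)\ge\sum_\theta\langle\Pi\psi_\theta,h_\theta\Pi\psi_\theta\rangle\ge(1-o(1))\,\mathcal M .$$
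Taking $z$ close to its upper limit completes the proof of Theorem 1. ∎

## 6. Physical consequences

### 6.1 A critical line

We prove Theorem 2. Take the pair $(x',x)$ of Section 2.3, with $J$ conditioned on $\Omega_N$. By Theorem 1, Eq. (4) and Proposition 4, both $\mathbb E\ln Z$ and $I(x';x|J)$ equal $Ns_0+o(N)$. Two things follow:

- The family has multiplier $\mu_{\rm th}$.
- $\mathbb E\,\mathrm{KL}(\pi_{x'}\|P_{x'})=o(N)$.

The correlation in the theorem is the mean overlap along periodic paths. Half of such a path is a Langevin bridge from $x'$ to $x$. By the second point, its law has relative entropy $o(N)$ with respect to Langevin dynamics started from $\nu_J$. By Girsanov's formula, the same holds on $[0,\tau]$ for the process of Section 3 with $\kappa=0$.

On $\Omega_N$ the Langevin generator has curvature bounded below. Its transition laws therefore satisfy a log-Sobolev inequality with a constant independent of $N$ [21]. Given the starting point, the overlap at time $\tau$ thus concentrates with exponentially small failure probability. The entropy inequality transfers this concentration to the other two processes. All three have the same limiting overlap, which Proposition 5 identifies.

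For the last assertion, put $c=C-q_{\rm th}$ and $w=1-q_{\rm th}$. Equation (2) becomes
$$-c'(\tau)=\frac{c(\tau)}w-\int_0^\tau\big[\xi'(C(\tau-u))-\xi'(q_{\rm th})\big]\big(-c'(u)\big)\,du .$$
By convexity, the bracket is at least $\xi''(q_{\rm th})\,c(\tau-u)$. If $c$ were integrable, integrating over $\tau$ would give
$$w\le\frac{1-z(q_{\rm th})}w\int_0^\infty c\,d\tau=0,$$
a contradiction. ∎

### 6.2 Sectors with fermions

We prove Theorem 3. By Weitzenböck's formula, $\mathsf H_n$ is the sum of three terms:

- the connection Laplacian on $n$-forms;
- the scalar potential of $\mathsf H$;
- curvature and Hessian terms, of norm at most $Kn$ on $\Omega_N$.

The heat kernel of the first two terms is dominated in norm by the scalar one [22]. This gives
$$\operatorname{tr}e^{-t\mathsf H_n}\le\binom{N-1}n\,e^{Knt}\,Z(t).$$

Conversely, let $dx_A$ be the coordinate $n$-forms restricted to the sphere. They satisfy
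$$\sum_A|dx_A|^2=\binom{N-1}n,\qquad\sum_A|\nabla dx_A|^2=\frac nN\binom{N-1}n .$$
After normalization, $\psi\mapsto(\psi\,dx_A)_A$ is an isometry into $\binom Nn$ copies of the space of $n$-forms. The cross terms cancel because the first sum is constant, so the quadratic form increases by at most $Kn+1$. The min–max principle gives
$$\binom Nn\operatorname{tr}e^{-t\mathsf H_n}\ge e^{-(Kn+1)t}Z(t).$$
For $n=o(N)$ and fixed $t$, all the extra factors are $e^{o(N)}$. ∎

Ref. [1] suggests that the entropy with $n$ fermions counts the saddles of index $n$, in the limit $T\to0$ when the spins are spherical. For fixed $n$, the mean number of these saddles has exponent $\Sigma(1)$ [7]. Theorem 3 shows that the two exponents agree exactly when $T\le T_{\rm th}$.

## 7. Perspectives

Several questions raised in Ref. [1] are not settled here.

Theorem 2 concerns times that stay fixed as $\beta_q\to\infty$. It does not determine the timescale for leaving the plateau, nor the specific heat. Both require the leading correction to (1).

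Ref. [1] also adds a small multiple of the energy to the Hamiltonian, in order to select the liquid above $T_{\rm mct}$. Our theorems concern the unmodified Hamiltonian. Between $T_{\rm mct}$ and $T_{\rm th}$, Section 4.3 does not show that the liquid carries zero entropy.

Mixtures of several values of $p$, and extensive fermion numbers, also remain open.

## 8. Conclusions

For the spherical $p$-spin glass, the slow modes and the TAP states are equally numerous to exponential order, at every bath temperature. The zero-temperature entropy on which the analogy with the SYK model rests is given by (1). Below $T_{\rm th}$ it is carried by the threshold states, and the associated quantum system is critical.
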